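\documentclass[11pt,a4paper,reqno]{article}
\usepackage[a4paper,width=145mm,top=25mm,bottom=30mm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Slab}{\mathbb S}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\BKT}{\mathrm{BKT}}
\newcommand{\Vil}{\mathrm{Vil}}
\newcommand{\Star}{\mathsf{Star}}
\newcommand{\wh}{\widehat}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{A Grimmett--Marstrand theorem for the XY model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
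We consider the XY model on $\Z^d$, $d\ge3$. On the whole lattice, it is spontaneously magnetised when $\beta>\beta_c$. On a slab $\Z^2\times\{0,\dots,L-1\}^{d-2}$ it is never magnetised, and undergoes a Berezinskii--Kosterlitz--Thouless transition instead. We prove that the transition point of the slab converges to $\beta_c$ as $L\to\infty$. The corresponding statement is known for percolation and for real-valued spins, by methods that do not apply to a continuous symmetry. We also show that, for every $\beta>\beta_c$, cubes with free boundary conditions are ordered up to their boundary, and that the coarse-grained model dominates a Villain model at arbitrarily low temperature. The main step adapts to spin correlations a sprinkling argument introduced for percolation by Contreras, Martineau and Tassion.
\end{abstract}

\section{Introduction}

\subsection{General context}

Grimmett and Marstrand \cite{GM90} proved that supercritical Bernoulli percolation on $\Z^d$, $d\ge3$, already percolates in a thick enough two-dimensional slab. Through coarse-graining \cite{Pis96}, such a theorem reduces the study of the whole supercritical phase to that of a perturbative regime. It has been extended to the Ising model \cite{Bod05,Sev23}, to the $\varphi^4$ model \cite{GPPS25}, and recently to general even real-valued spins \cite{GKPPS26}. In all these spin systems, the broken symmetry is discrete. The present paper treats the simplest model with a continuous symmetry.

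\paragraph{The XY model} Let $\T=\mathbb R/2\pi\Z$, equipped with its uniform probability measure. Let $\Lambda\subset\Z^d$ be finite, and let $E(\Lambda)$ be the set of nearest-neighbour edges with both endpoints in $\Lambda$. The XY model on $\Lambda$ at inverse temperature $\beta\ge0$, with field $h\in[0,\infty)^\Lambda$ and free boundary conditions, is the probability measure $\av{\cdot}^h_{\Lambda,\beta}$ on $\T^\Lambda$ with density
\begin{equation}\label{eq:XY}
\frac1{Z^h_{\Lambda,\beta}}\exp\Big(\beta\sum_{xy\in E(\Lambda)}\cos(\theta_x-\theta_y)+\sum_{x\in\Lambda}h_x\cos\theta_x\Big).
\end{equation}
Its two-point function and its magnetisation are
\[
G^h_{\Lambda,\beta}(x,y)=\av{\cos(\theta_x-\theta_y)}^h_{\Lambda,\beta}
\qquad\text{and}\qquad
m^h_{\Lambda,\beta}(x)=\av{\cos\theta_x}^h_{\Lambda,\beta}.
\]
We omit $h$ when it is zero. By Ginibre's inequality \cite{Gin70}, both quantities are nondecreasing in $\Lambda$, $\beta$ and $h$, so they are defined for infinite $\Lambda$ as monotone limits. Using constant fields, set
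\[
m^*(\beta)=\lim_{h\downarrow0}m^h_{\Z^d,\beta}(0)
\qquad\text{and}\qquad
\beta_c=\inf\{\beta\ge0: m^*(\beta)>0\}.
\]
For $d\ge3$, one has $0<\beta_c<\infty$ \cite{FSS76}.

\paragraph{Slabs} Let $\Slab_L=\Z^2\times\{0,\dots,L-1\}^{d-2}$. By the Mermin--Wagner theorem, the model on $\Slab_L$ has no long-range order at any temperature. It does have a Berezinskii--Kosterlitz--Thouless (BKT) transition, from exponential to power-law decay of correlations. The transition point is
\[
\beta_\BKT(\Slab_L)=\sup\big\{\beta\ge0: G_{\Slab_L,\beta}(x,y)\text{ decays exponentially in }|x-y|\big\}.
\]
It is nonincreasing in $L$, and finite by the theorem of Fr\"ohlich and Spencer \cite{FS81}.

\paragraph{The slab problem} Does $\beta_\BKT(\Slab_L)$ converge to $\beta_c$? A positive answer is a basic assumption of the physical theory of superfluid films \cite{AHNS80}, where it says that the transition of a thick helium film occurs near the $\lambda$-point of the bulk. It is well supported numerically: see \cite{Has09} and the references there. To our knowledge, it had not been proved. The question differs from its predecessors in that the order present in the bulk cannot survive in any slab: one has to match two transitions of different natures.

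\subsection{Main results}

Throughout the paper, $d\ge3$ is fixed. Our first result answers the question above.

\begin{theorem}\label{thm:slab}
We have $\beta_\BKT(\Slab_L)\ge\beta_c$ for every $L\ge1$, and
\[
\lim_{L\to\infty}\beta_\BKT(\Slab_L)=\beta_c.
\]
\end{theorem}

The second one says that, anywhere in the ordered phase, thick slabs are as close to being ordered as one can hope.

\begin{theorem}\label{thm:exponent}
Let $\beta>\beta_c$ and $\eta>0$. There exist $L_0\ge1$ and $c>0$ such that
\[
\forall L\ge L_0\quad\forall x,y\in\Slab_L\qquad G_{\Slab_L,\beta}(x,y)\ge c\,(1+|x-y|)^{-\eta}.
\]
\end{theorem}

The third one concerns finite volume. Write $Q_n=\{0,\dots,n-1\}^d$.

\begin{theorem}\label{thm:cube}
Let $\beta>\beta_c$. There exists $c>0$ such that
\[
\forall n\ge1\quad\forall x,y\in Q_n\qquad G_{Q_n,\beta}(x,y)\ge c.
\]
In particular, the two-point function of the half-space $\mathbb N\times\Z^{d-1}$ with free boundary conditions is bounded below by $c$, including between boundary points.
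\end{theorem}

\subsection{Comments}\label{sec:comments}

\paragraph{Previous work on discrete symmetries} The proofs in \cite{Bod05,Sev23,GPPS25,GKPPS26} start from the positivity of the surface tension \cite{LP81}. An interface across $Q_n$ then costs a free energy of order $n^{d-1}$, which can absorb an error $o(n^{d-1})$ made in passing from wired to free boundary conditions. Surface-order costs also drive the recent approach to percolation in \cite{DERST26}. For the XY model, a slow rotation of the spins across $Q_n$ costs only $O(n^{d-2})$, so this route is closed.

\paragraph{The idea taken from percolation} Contreras, Martineau and Tassion \cite{CMT24} found a route to the Grimmett--Marstrand theorem that needs no surface-order input. Their main new argument \cite[Section~7]{CMT24} runs as follows. Suppose that the two-point function in a finite region is noticeably smaller than what one gets by allowing connections through infinity. Then many disjoint clusters must be present, so a certain logarithmic derivative is very large, and a small increase of the parameter (a \emph{sprinkling}) has an exponentially large effect.

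We use the same mechanism, with a weak magnetic field in the role of infinity. If the two-point function without the field is noticeably smaller than with it, then the discrepancy must show along many essentially disjoint paths, and the $\beta$-derivative of $\log(Z^h/Z)$ is very large. But $\log(Z^h/Z)$ is bounded by the total strength of the field. Hence the discrepancy cannot persist under sprinkling. As in \cite[Section~3]{CMT24}, we then iterate over scales with summable sprinklings. Unlike there, we have neither clusters nor independence, and their part is played by correlation inequalities.

\paragraph{Other sources} Section~\ref{sec:lemmas} rests on Ginibre's duplicated variables \cite{Gin70}. Controlling all correlations of two ordered states by their energy difference goes back to Lebowitz \cite{Leb77}, and to \cite{BFL77,MMP78} for rotators; inequality \eqref{eq:grad} is a quantitative form of this idea. Lebowitz and Pfister \cite{LP81} combined such an inequality with differentiation in $\beta$. Inequality \eqref{eq:par} and Lemma~\ref{lem:gain} have analogues for lattice Gaussians, due to Regev and Stephens-Davidowitz \cite{RS17}.

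Replacing a block of spins by a simpler system, as we do in Section~\ref{sec:coarse}, is in the spirit of Wells' inequality \cite{Wel77}. Dario and Garban \cite{DG23} used that inequality to study XY models on percolation clusters. Their comparison loses a constant factor in $\beta$, whereas we need one that is valid down to $\beta_c$.

\paragraph{Scope} Theorem~\ref{thm:exponent} fails for $\eta=0$, by Mermin--Wagner. We obtain no rate of convergence in Theorem~\ref{thm:slab}. We neither use nor prove exponential decay on $\Z^d$ for $\beta<\beta_c$. Reflection positivity enters the proofs only for the inequality $\beta_\BKT(\Slab_L)\ge\beta_c$.

\subsection{Definitions and notation}\label{sec:notation}

\paragraph{Cubes} A \emph{cube of side $n$} is a translate $Q$ of $Q_n$. It has $2d$ \emph{faces}, obtained by fixing one coordinate to its minimal or maximal value. We denote by $\mu_Q$ the uniform probability measure on $Q$, and by $\nu_Q$ the average of the uniform probability measures on the $2d$ faces.

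\paragraph{Weights} Let $A$ be a finite set. A \emph{weight} on $\T^A$ is a continuous function $W:\T^A\to(0,\infty)$ such that $W(-\theta)=W(\theta)$. We write $\av{\cdot}_W$ and $\Cov_W$ for the expectation and covariance under the probability density proportional to $W$, and we set
\[
\wh W(k)=\av{e^{ik\cdot\theta}}_W=\av{\cos(k\cdot\theta)}_W,\qquad k\in\Z^A.
\]
The vector $k$ is \emph{neutral} if $\sum_xk_x=0$. Its Euclidean norm is $|k|$, and $(\delta_x)_{x\in A}$ is the canonical basis of $\Z^A$. For the weight \eqref{eq:XY}, we write $G^h_{\Lambda,\beta}[k]$ instead of $\wh W(k)$.

\paragraph{The Villain model} For $t>0$, consider the weight on $\T$ given by
\[
V_t(\theta)=\sum_{j\in\Z}e^{-tj^2/2}e^{ij\theta}=\sqrt{2\pi/t}\,\sum_{j\in\Z}e^{-(\theta+2\pi j)^2/2t}.
\]
The Villain model at inverse temperature $\kappa$ on a finite set $U\subset\Z^d$ has weight $\prod_{uv\in E(U)}V_{1/\kappa}(\theta_u-\theta_v)$. Its two-point function $G^\Vil_{U,\kappa}$ is nondecreasing in $U$ (see Section~\ref{sec:lemmas}), which defines it for infinite $U$.

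\paragraph{Quoted results} We use the following three results without proof. They appear only in Section~\ref{sec:slabs}.
\begin{enumerate}[label=(Q\arabic*)]
\item\label{q:FS} \emph{Power-law decay for the planar Villain model} \cite{FS81}. For every $\eta>0$, there exist $\kappa,c>0$ such that $G^\Vil_{\Z^2,\kappa}(u,v)\ge c(1+|u-v|)^{-\eta}$ for all $u,v\in\Z^2$. (For Theorem~\ref{thm:slab}, the absence of exponential decay at some $\kappa$ is enough; see \cite{AHPS21} for another proof of it.)
\item\label{q:LR} \emph{The Lieb--Rivasseau inequality} \cite{Lie80,Riv80}. If $B\subset\Lambda\setminus\{x,y\}$ is finite and meets every path from $x$ to $y$ in $\Lambda$, then
\[
G_{\Lambda,\beta}(x,y)\le\sum_{z\in B}G_{\Lambda,\beta}(x,z)\,G_{\Lambda,\beta}(z,y).
\]
\item\label{q:IR} \emph{The infrared bound} \cite{FSS76}. Let $G^{\rm per}_N$ be the zero-field two-point function of the XY model on $(\Z/N\Z)^d$, where $N\ge4$ is even and $\beta>0$. There is $C=C(d)$ such that, for every nonzero $q\in\frac{2\pi}N\Z^d\cap(-\pi,\pi]^d$,
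\[
\sum_xG^{\rm per}_N(0,x)e^{iq\cdot x}\le\frac C{\beta|q|^2}.
\]
\end{enumerate}

\subsection{Organisation of the paper}

The central statement is the following proposition. It does for the XY model what Pisztora's coarse-graining does for random-cluster models: it bounds the model at any $\beta>\beta_c$ from below by a model deep in the perturbative regime.

\begin{proposition}\label{prop:main}
Let $\beta>\beta_c$. There exists $c>0$ such that, for every $\kappa>0$, one can find $L\ge1$ with the following property. For every $U\subset\Z^d$ and all $u,v\in U$,
\[
\forall x\in Lu+Q_L\quad\forall y\in Lv+Q_L\qquad
G_{LU+Q_L,\beta}(x,y)\ge c\,G^\Vil_{U,\kappa}(u,v).
\]
\end{proposition}

\paragraph{\it Section~\ref{sec:lemmas}: Correlation lemmas} We phrase Ginibre's method as the positivity of a kernel, and extract from it the inequalities needed later.

\paragraph{\it Section~\ref{sec:seed}: Removing a seed via sprinkling} This is the main argument. A \emph{seed} is a magnetic field spread over a cube. We show that a seed that orders its cube, and whose total strength is a small power of the side length, does little more than select a direction.

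\paragraph{\it Section~\ref{sec:renorm}: Renormalisation of the magnetisation} We merge the seeds of neighbouring cubes and weaken them, scale after scale. This gives a finite-size criterion for long-range order, and Theorem~\ref{thm:cube}.

\paragraph{\it Section~\ref{sec:indep}: Decorrelation of boundary spins} We show that suitably chosen spins on the boundary of a large cube are almost independent, up to a global rotation.

\paragraph{\it Section~\ref{sec:coarse}: Proof of Proposition~\ref{prop:main}} We turn this approximate description into an exact correlation inequality, which can be applied to all the blocks at once.

\paragraph{\it Section~\ref{sec:slabs}: Proof of the slab theorems} Theorem~\ref{thm:exponent} follows from Proposition~\ref{prop:main}. For the inequality $\beta_\BKT(\Slab_L)\ge\beta_c$, we show that sprinkling in a slab improves the decay exponent, and compare the result with the infrared bound.

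\section{Correlation lemmas}\label{sec:lemmas}

\subsection{Domination of weights}

Let $W$ and $W'$ be weights on $\T^A$. We say that $W$ \emph{dominates} $W'$, and write $W\succeq W'$, if the real symmetric kernel
\[
K(\xi,\zeta)=W(\xi-\zeta)\,W'(\xi+\zeta),\qquad \xi,\zeta\in\T^A,
\]
is positive semidefinite. We say that $W$ is \emph{ferromagnetic} if $W\succeq W$. We never use transitivity of $\succeq$.

\begin{lemma}\label{lem:dom}
\begin{enumerate}[label=(\alph*)]
\item We have $W\succeq W'$ if and only if, for each coset $\mathcal C$ of $2\Z^A$ in $\Z^A$, the following matrix is positive semidefinite:
\begin{equation}\label{eq:matrix}
\Big(\wh W\big(\tfrac{a+a'}2\big)\,\wh{W'}\big(\tfrac{a-a'}2\big)\Big)_{a,a'\in\mathcal C}.
\end{equation}
\item If $W_1\succeq W_1'$ and $W_2\succeq W_2'$, then $W_1W_2\succeq W_1'W_2'$. Domination is also preserved when both weights are composed with a continuous homomorphism $\T^B\to\T^A$, and when the same variables are integrated out of both.
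\item On $\T$, we have $e^{J\cos}\succeq e^{J'\cos}$ for $J\ge J'\ge0$, as well as $V_t\succeq V_t$ and $V_t\succeq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $K$ is continuous, it is positive semidefinite if and only if the matrix
\[
\iint e^{ia\cdot\xi-ia'\cdot\zeta}K(\xi,\zeta)\,d\xi\,d\zeta,\qquad a,a'\in\Z^A,
\]
is. If $a_x-a'_x$ is odd for some $x$, shifting both $\xi_x$ and $\zeta_x$ by $\pi$ shows that the entry vanishes. Otherwise, write
\[
a\cdot\xi-a'\cdot\zeta=\tfrac{a+a'}2\cdot(\xi-\zeta)+\tfrac{a-a'}2\cdot(\xi+\zeta).
\]
The map $(\xi,\zeta)\mapsto(\xi-\zeta,\xi+\zeta)$ is a surjective endomorphism of $\T^A\times\T^A$, so it preserves the uniform measure. The entry is therefore that of \eqref{eq:matrix}, multiplied by $\int W\int W'$.

(b) The first claim is Schur's product theorem, and the second one is immediate from the definition. Integrating out variables amounts to extracting a principal submatrix of \eqref{eq:matrix}.

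(c) The kernel
\[
J\cos(\xi-\zeta)+J'\cos(\xi+\zeta)=(J+J')\cos\xi\cos\zeta+(J-J')\sin\xi\sin\zeta
\]
is positive semidefinite, hence so is its exponential. For the pair $(V_t,V_t)$, the matrix \eqref{eq:matrix} is $e^{-ta^2/4}e^{-ta'^2/4}$. For the pair $(V_t,1)$, it is diagonal with positive entries.
\end{proof}

\begin{lemma}\label{lem:ineq}
Let $k,l\in\Z^A$. If $W\succeq W'$, then
\begin{gather}
|\wh{W'}(k)|\le\wh W(k),\label{eq:mono}\\
\big(\wh W(k)\wh{W'}(l)-\wh W(l)\wh{W'}(k)\big)^2\le2\big(\wh W(k-l)-\wh{W'}(k-l)\big).\label{eq:grad}
\end{gather}
If $W$ is ferromagnetic, then $\wh W\ge0$ and, for every $j\in\Z$,
\begin{gather}
\wh W(k+l)\,\wh W(k-l)\ge\wh W(k)^2\,\wh W(l)^2,\label{eq:par}\\
\wh W(jk)\ge\wh W(k)^{j^2}.\label{eq:harm}
\end{gather}
\end{lemma}

\begin{proof}
Write \eqref{eq:matrix} as the Gram matrix of vectors $\mathbf e_a$, so that $\|\mathbf e_a\|^2=\wh W(a)\le1$. We have
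\[
(\mathbf e_k,\mathbf e_{-k})=\wh{W'}(k),\qquad
(\mathbf e_{k+l},\mathbf e_{k-l})=\wh W(k)\wh{W'}(l),\qquad
(\mathbf e_{k+l},\mathbf e_{l-k})=\wh W(l)\wh{W'}(k).
\]
The Cauchy--Schwarz inequality gives \eqref{eq:mono} from the first identity and \eqref{eq:par} from the second. Applied to $\mathbf e_{k+l}$ and $\mathbf e_{k-l}-\mathbf e_{l-k}$, it gives \eqref{eq:grad}.

For \eqref{eq:harm}, we may assume that $\wh W(k)>0$ and $j\ge0$. By \eqref{eq:par} and induction, the numbers $y_j=-\log\wh W(jk)$ are finite and satisfy $y_{j+1}-y_j\le y_j-y_{j-1}+2y_1$. As $y_0=0$, this yields $y_j\le j^2y_1$.
\end{proof}

In particular, XY and Villain weights are ferromagnetic. Their coefficients $\wh W(k)$ can only increase when an edge is added, or when an XY coupling or a field is increased. We refer to this as \emph{monotonicity}.

\begin{lemma}\label{lem:cov}
Let $W$ be ferromagnetic, fix $l\in\Z^A$, and set $D(k)=\Cov_W(\cos(l\cdot\theta),\cos(k\cdot\theta))$. For all $k,k'\in\Z^A$, we have $0\le D(k)\le1$ and
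\begin{gather}
\tfrac14\big(\wh W(l+k)-\wh W(l-k)\big)^2\le D(k)^2+2D(k)\wh W(l),\label{eq:sin}\\
\big(D(k)\wh W(k')-D(k')\wh W(k)\big)^2\le D(k-k').\label{eq:covgrad}
\end{gather}
\end{lemma}

\begin{proof}
The arithmetic mean of $\wh W(l+k)$ and $\wh W(l-k)$ is $D(k)+\wh W(l)\wh W(k)$. By \eqref{eq:par}, their geometric mean is at least $\wh W(l)\wh W(k)$. Hence $D(k)\ge0$, and $D(k)\le1$ is clear. The left-hand side of \eqref{eq:sin} is the difference of the squares of the two means, which gives \eqref{eq:sin}.

For \eqref{eq:covgrad}, multiply the kernel $W(\xi-\zeta)W(\xi+\zeta)$ by
\[
\cos(l\cdot(\xi-\zeta))-\cos(l\cdot(\xi+\zeta))=2\sin(l\cdot\xi)\sin(l\cdot\zeta).
\]
The product is positive semidefinite. By the computation in Lemma~\ref{lem:dom}(a), so is the matrix
\[
\Big(D\big(\tfrac{a+a'}2\big)\wh W\big(\tfrac{a-a'}2\big)-\wh W\big(\tfrac{a+a'}2\big)D\big(\tfrac{a-a'}2\big)\Big)_{a,a'\in\mathcal C}
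\]
for each coset $\mathcal C$. Its diagonal entries are the numbers $D(a)$. Taking $a=k+k'$ and $a'=k-k'$ bounds the left-hand side of \eqref{eq:covgrad} by $D(k+k')D(k-k')$.
\end{proof}

\subsection{Consequences for the two-point function}

Let $I_0(s)=\int_\T e^{s\cos\phi}d\phi$ and $\rho=I_0'/I_0$. Thus $\rho(s)$ and $\rho'(s)$ are the mean and the variance of $\cos\phi$ for the weight $e^{s\cos\phi}$. It follows that $\rho$ is increasing, and that
\begin{equation}\label{eq:rho}
\forall s>0\qquad 0<\rho(s)\le\min(s,1)\qquad\text{and}\qquad1-\rho(s)\le C/s,
\end{equation}
where the last bound comes from Laplace's method.

\begin{lemma}\label{lem:chain}
We have $G^h_{\Lambda,\beta}(x,y)\ge m^h_{\Lambda,\beta}(x)\,m^h_{\Lambda,\beta}(y)$ and $G_{\Lambda,\beta}(x,y)\ge G_{\Lambda,\beta}(x,z)\,G_{\Lambda,\beta}(z,y)$. If $x$ and $y$ are joined by a path of length $r$ in $\Lambda$, then $G_{\Lambda,\beta}(x,y)\ge\rho(\beta)^r$.
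\end{lemma}

\begin{proof}
We may assume that $\Lambda$ is finite. The density \eqref{eq:XY} is a power series with nonnegative coefficients in the variables $\cos\theta_z$ and $\sin\theta_z$, and every monomial in these variables has a nonnegative integral. Hence $\av{\sin\theta_x\sin\theta_y}^h\ge0$. Also, $\av{\cos\theta_x\cos\theta_y}^h\ge m^h(x)m^h(y)$ by Lemma~\ref{lem:cov}. Adding up gives the first inequality.

In zero field, rotation invariance allows us to condition on $\theta_z=0$. The other spins then form an XY model with a nonnegative field, and the first inequality gives the second one. The third follows by monotonicity, keeping only the edges of the path.
\end{proof}

The next lemma is our substitute for clusters. It says that if a field changes the correlation between $x$ and $y$, then it changes the energy along \emph{every} path from $x$ to $y$.

\begin{lemma}\label{lem:path}
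For an edge $e=zz'$ of $\Lambda$, set $\Delta_e=G^h_{\Lambda,\beta}(z,z')-G_{\Lambda,\beta}(z,z')\ge0$. Let $\gamma$ be a path in $\Lambda$ from $x$ to $y$ such that $G^h_{\Lambda,\beta}(x,z)\ge g>0$ for every vertex $z$ of $\gamma$. Then
\[
0\le G^h_{\Lambda,\beta}(x,y)-G_{\Lambda,\beta}(x,y)\le\frac{\sqrt2}{g^2}\sum_{e\in\gamma}\sqrt{\Delta_e}.
\]
\end{lemma}

\begin{proof}
Let $f(z)=G_{\Lambda,\beta}(x,z)/G^h_{\Lambda,\beta}(x,z)\in[0,1]$, so that $f(x)=1$. Apply \eqref{eq:grad} to the weights with and without the field, with $k=\delta_z-\delta_x$ and $l=\delta_{z'}-\delta_x$ (for infinite $\Lambda$, pass to the limit in this inequality). We get $|f(z)-f(z')|\le g^{-2}\sqrt{2\Delta_{zz'}}$ for every edge $zz'$ of $\gamma$. To conclude, sum along $\gamma$ and note that the difference to be bounded is at most $1-f(y)$.
\end{proof}

The following consequence is essentially contained in \cite{MMP78}. It is the only point where the definition of $\beta_c$ enters the proof of Proposition~\ref{prop:main}.

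\begin{corollary}\label{cor:free}
If $\beta>\beta_c$, then $\inf_{x,y}G_{\Z^d,\beta}(x,y)>0$.
\end{corollary}

\begin{proof}
Let $h>0$ be a constant field. The function $b\mapsto\log(Z^h_{Q_n,b}/Z_{Q_n,b})$ takes values in $[0,hn^d]$, by Jensen's inequality, and its derivative is $\sum_e\Delta_e$. Integrate over $[0,\beta]$, divide by $n^d$ and let $n\to\infty$. By monotonicity and the symmetries of $\Z^d$, we obtain that, for every edge $zz'$,
\[
\int_0^\beta\big(G^h_{\Z^d,b}(z,z')-G_{\Z^d,b}(z,z')\big)\,db\le h.
\]
The integrand is nonnegative, nondecreasing in $h$, and the same for all edges. Hence there is $b\in(\beta_c,\beta)$ at which it tends to $0$ as $h\downarrow0$. By Lemma~\ref{lem:chain}, $G^h_{\Z^d,b}\ge m^*(b)^2>0$. Lemma~\ref{lem:path} then gives
\[
G_{\Z^d,\beta}(x,y)\ge G_{\Z^d,b}(x,y)=\lim_{h\downarrow0}G^h_{\Z^d,b}(x,y)\ge m^*(b)^2.\qedhere
\]
\end{proof}

\section{Removing a seed via sprinkling}\label{sec:seed}

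Let $\Lambda$ be finite, let $Q\subset\Lambda$ be a cube, and let $\mu\in\{\mu_Q,\nu_Q\}$. The \emph{seed of strength $s\ge0$} is the field $h=s\mu$. It multiplies the zero-field weight by $e^{s\re M}$, where
\[
M=\sum_{x\in Q}\mu(x)e^{i\theta_x}.
\]
At a given inverse temperature $b$, set
\[
w_s=\frac{I_0(s|M|)}{\av{I_0(s|M|)}_{\Lambda,b}}.
\]
The zero-field measure is invariant under global rotations of the spins. Averaging over these rotations, we find that, for every rotation-invariant function $F$ and every $x\in\Lambda$,
\begin{equation}\label{eq:rot}
\av F^{s\mu}_{\Lambda,b}=\av{Fw_s}_{\Lambda,b}
\qquad\text{and}\qquad
m^{s\mu}_{\Lambda,b}(x)=\big\langle\cos(\theta_x-\arg M)\,\rho(s|M|)\,w_s\big\rangle_{\Lambda,b}.
\end{equation}
So if $w_s$ is close to $1$, the seed orients the configuration without otherwise affecting it.

\begin{proposition}\label{prop:seed}
Let $\Lambda$ be finite, let $Q\subset\Lambda$ be a cube of side $n$, and let $\mu\in\{\mu_Q,\nu_Q\}$. Let $\beta\ge0$ and $H,\varepsilon,g>0$. Assume that
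\begin{equation}\label{eq:hyp}
\forall x,y\in Q\qquad G^{H\mu}_{\Lambda,\beta}(x,y)\ge g.
\end{equation}
Then there exists $b\in[\beta,\beta+\varepsilon]$ such that
\begin{equation}\label{eq:tau}
\forall s\in[0,H]\qquad\av{|w_s-1|}_{\Lambda,b}\le\tau,
\qquad\text{where}\quad\tau=\frac Hg\Big(\frac{8dH}{\varepsilon\,n^{d-2}}\Big)^{1/4}.
\end{equation}
\end{proposition}

\begin{proof}
For $b\in[\beta,\beta+\varepsilon]$, consider the average deficit of the two-point function,
\[
\Gamma(b)=\sum_{x,y}\mu(x)\mu(y)\big(G^{H\mu}_{\Lambda,b}(x,y)-G_{\Lambda,b}(x,y)\big)
=\av{|M|^2}^{H\mu}_{\Lambda,b}-\av{|M|^2}_{\Lambda,b},
\]
and the free energy of the seed,
\[
\Phi(b)=\log\big(Z^{H\mu}_{\Lambda,b}/Z_{\Lambda,b}\big)=\log\av{I_0(H|M|)}_{\Lambda,b}\in[0,H].
\]
With the notation of Lemma~\ref{lem:path}, we have $\Phi'(b)=\sum_{e\in E(\Lambda)}\Delta_e$.

\medskip\noindent\emph{Step 1: a deficit forces a large derivative.} We claim that
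\begin{equation}\label{eq:steep}
\Phi'(b)\ge\frac{g^4}{8d}\,n^{d-2}\,\Gamma(b)^2.
\end{equation}
Let $X$, $Y$, $Z$ be independent, with $X$ and $Y$ of law $\mu$ and $Z$ uniform in $Q$. Join $X$ to $Z$ by $d$ straight segments, correcting one coordinate at a time. If $\mu=\mu_Q$, treat the coordinates in their natural order. If $\mu=\nu_Q$, sample $X$ by first choosing a face, and start with the coordinate normal to that face. In both cases, while a given coordinate is being corrected, the $d-1$ others are independent and uniform. A given edge is therefore used with probability at most $n^{1-d}$.

Join $Y$ to $Z$ in the same way. This produces a random path in $Q$ from $X$ to $Y$, and the expected number $\pi(e)$ of times it uses an edge $e$ is at most $2n^{1-d}$. As $Q$ has at most $dn^d$ edges, $\sum_e\pi(e)^2\le4dn^{2-d}$. By monotonicity, \eqref{eq:hyp} also holds at $b$. Lemma~\ref{lem:path} and the Cauchy--Schwarz inequality give
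\[
\Gamma(b)\le\frac{\sqrt2}{g^2}\sum_e\pi(e)\sqrt{\Delta_e}\le\frac1{g^2}\big(8d\,n^{2-d}\,\Phi'(b)\big)^{1/2},
\]
which is \eqref{eq:steep}.

\medskip\noindent\emph{Step 2: sprinkling.} Since $\Phi$ takes values in $[0,H]$, there is $b\in[\beta,\beta+\varepsilon]$ such that $\Phi'(b)\le H/\varepsilon$. Fix such a $b$. By \eqref{eq:steep}, we have $\Gamma(b)\le(\tau/H)^2$.

\medskip\noindent\emph{Step 3: from the two-point function to total variation.} Let $s\in[0,H]$, and work under $\av\cdot=\av\cdot_{\Lambda,b}$. By \eqref{eq:rot} and monotonicity,
\[
\Cov(w_s,|M|^2)=\av{|M|^2}^{s\mu}_{\Lambda,b}-\av{|M|^2}_{\Lambda,b}\le\Gamma(b).
\]
By \eqref{eq:rho}, the derivative of $r\mapsto\log I_0(sr)$ lies between $0$ and $s^2r$. Hence $w_s$ and $\frac12s^2|M|^2-\log w_s$ are both nondecreasing functions of the real variable $|M|$, and their covariance is nonnegative. Moreover, $\av{w_s}=1$, so $\av{\log w_s}\le0$. Therefore,
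\[
\av{w_s\log w_s}\le\Cov(w_s,\log w_s)\le\tfrac12s^2\Cov(w_s,|M|^2)\le\tfrac12\tau^2.
\]
Pinsker's inequality $\av{|w_s-1|}^2\le2\av{w_s\log w_s}$ completes the proof.
\end{proof}

\section{Renormalisation of the magnetisation}\label{sec:renorm}

Corollary~\ref{cor:free} says that a cube of side $n$ is ordered if the boundary is far enough from it, but gives no control on how far. The following finite-size criterion makes such a control unnecessary.

\begin{proposition}\label{prop:criterion}
For every $g\in(0,1]$, there exists $n_*$ such that the following holds for all $n\ge n_*$, $J\ge0$ and $\beta\ge0$. Let $\Lambda$ be finite and let $B\subset\Lambda$ be a cube of side $2^Jn$, partitioned into cubes of side $n$. If $G_{\Lambda,\beta}(x,y)\ge g$ whenever $x$ and $y$ lie in the same cube of the partition, then
\[
\forall x,y\in B\qquad G_{\Lambda,\beta+15n^{-1/10}}(x,y)\ge g^2/288.
\]
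\end{proposition}

We need two lemmas. The first one initialises the induction on scales.

\begin{lemma}\label{lem:start}
Let $Q\subset\Lambda$ be a cube such that $G_{\Lambda,\beta}(x,y)\ge g$ for all $x,y\in Q$, and let $\mu\in\{\mu_Q,\nu_Q\}$. Then $m^{s\mu}_{\Lambda,\beta}(x)\ge g/6$ for all $s\ge1$ and $x\in Q$.
\end{lemma}

\begin{proof}
By monotonicity, we may take $s=1$. We have
\[
m^\mu_{\Lambda,\beta}(x)\ge e^{-1}\av{\cos\theta_x\,e^{\re M}}_{\Lambda,\beta}.
\]
Expand the exponential. Each term is a nonnegative combination of coefficients $G_{\Lambda,\beta}[k]\ge0$. By rotation invariance, the term of order one is $\frac12\sum_y\mu(y)G_{\Lambda,\beta}(x,y)\ge g/2$. Finally, $2e\le6$.
\end{proof}

The second lemma states that a seed which only selects a direction can be weakened at almost no cost.

\begin{lemma}\label{lem:weaken}
For every $a\in(0,1]$, there exists $C_a$ such that the following holds. Let $\Lambda$ be finite, let $Q\subset\Lambda$ be a cube, and let $\mu=\mu_Q$. Assume that $m^{H\mu}_{\Lambda,b}\ge a$ on $Q$, and that $\av{|w_s-1|}_{\Lambda,b}\le\tau$ for every $s\in[0,H]$. Then
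\[
\forall s\in(0,H]\quad\forall x\in Q\qquad m^{s\mu}_{\Lambda,b}(x)\ge m^{H\mu}_{\Lambda,b}(x)-C_a(\tau+1/s).
\]
\end{lemma}

\begin{proof}
The claim is trivial when $C_a(\tau+1/s)\ge1$. We may thus assume that $\tau<a/6$, and that $H\ge s$ is large enough to ensure $I_0(Ha/2)\ge3I_0(Ha/4)$. Write $\av\cdot=\av\cdot_{\Lambda,b}$, and let $\mathrm P$ be the measure with field $H\mu$.

We first show that $|M|$ is unlikely to be small. Under $\mathrm P$, the mean of $\re M$ is at least $a$, so $\mathrm P[|M|\ge a/2]\ge a/2$. On the other hand,
\[
\mathrm P[w_H>3/2]=\av{w_H\mathbf 1_{w_H>3/2}}\le3\av{|w_H-1|}<a/2.
\]
Some configuration therefore satisfies both $|M|\ge a/2$ and $w_H\le3/2$. Since $w_H$ is proportional to $I_0(H|M|)$, it follows that $w_H\le1/2$ whenever $|M|\le a/4$. Consequently,
\[
\mathrm P[|M|\le a/4]\le\av{w_H\mathbf 1_{w_H\le1/2}}\le\av{|w_H-1|}\le\tau.
\]
Now \eqref{eq:rot} gives
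\begin{align*}
m^{H\mu}_{\Lambda,b}(x)-m^{s\mu}_{\Lambda,b}(x)
&\le\av{|w_H-w_s|}+\big\langle w_H\big(\rho(H|M|)-\rho(s|M|)\big)\big\rangle\\
&\le2\tau+\tau+1-\rho(sa/4),
\end{align*}
and we conclude by \eqref{eq:rho}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
Set $a=g/12$. Below, $C_1$ and $C_2$ depend only on $a$ and $d$. For $j\ge0$, let
\[
n_j=2^jn,\qquad H_j=n_j^{1/10},\qquad\varepsilon_j=n_j^{-1/10},\qquad
\beta_j=\beta+\sum_{i<j}\varepsilon_i,\qquad a_j=2a-C_2\sum_{i<j}\varepsilon_i.
\]
We have $\sum_{i\ge0}\varepsilon_i\le15n^{-1/10}$. Once $C_2$ is fixed, we take $n_*$ large enough that $a_j\ge a$ for every $j$. For $j\le J$, let $\mathcal Q_j$ be the partition of $B$ into cubes of side $n_j$. We prove by induction on $j\le J$ that
\begin{equation}\label{eq:induction}
\forall Q\in\mathcal Q_j\quad\forall x\in Q\qquad m^{H_j\mu_Q}_{\Lambda,\beta_j}(x)\ge a_j.
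\end{equation}
For $j=0$, this is Lemma~\ref{lem:start}.

Assume \eqref{eq:induction} for some $j<J$. Let $Q\in\mathcal Q_{j+1}$ and $H=2^dH_j$. The seed $H\mu_Q$ is the sum of the seeds $H_j\mu_{Q'}$ over the $2^d$ cubes $Q'\in\mathcal Q_j$ contained in $Q$. By monotonicity, $m^{H\mu_Q}_{\Lambda,\beta_j}\ge a_j$ on all of $Q$. By Lemma~\ref{lem:chain}, we get $G^{H\mu_Q}_{\Lambda,\beta_j}\ge a^2$ on $Q\times Q$. Proposition~\ref{prop:seed} thus provides $b\in[\beta_j,\beta_{j+1}]$ at which \eqref{eq:tau} holds. Since $d\ge3$, the corresponding value of $\tau$ satisfies
\[
\tau\le C_1H_j^{5/4}\varepsilon_j^{-1/4}n_j^{-1/4}=C_1\varepsilon_j.
\]
Apply Lemma~\ref{lem:weaken} at $b$, with $s=H_{j+1}\le H$. If we set $C_2=C_a(C_1+1)$, we obtain, for every $x\in Q$,
\[
m^{H_{j+1}\mu_Q}_{\Lambda,\beta_{j+1}}(x)\ge m^{H_{j+1}\mu_Q}_{\Lambda,b}(x)\ge a_j-C_2\varepsilon_j=a_{j+1}.
\]
The value of $b$ depends on $Q$, but the final inequality does not involve it. This completes the induction.

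At the last scale, \eqref{eq:induction} gives $G^{H_J\mu_B}_{\Lambda,\beta_J}\ge a^2$ on $B\times B$. We remove the last seed by one more application of Proposition~\ref{prop:seed}. Together with \eqref{eq:rot}, it yields $b\in[\beta_J,\beta_{J+1}]$ such that $G_{\Lambda,b}\ge a^2-C_1\varepsilon_J$ on $B\times B$. For $n_*$ large, this is at least $a^2/2=g^2/288$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
Fix $\beta'\in(\beta_c,\beta)$. By Corollary~\ref{cor:free}, $g=\frac12\inf G_{\Z^d,\beta'}$ is positive. Choose $n\ge n_*(g)$ such that $15n^{-1/10}\le\beta-\beta'$. Then choose $R$ such that
\[
\forall x,y\in Q_n\qquad G_{Q_n+\{-R,\dots,R\}^d,\beta'}(x,y)\ge g.
\]
Let $\Lambda$ be a cube of side $2^Jn+2R$, and let $B$ be the concentric cube of side $2^Jn$. By monotonicity and translation invariance, Proposition~\ref{prop:criterion} applies at $\beta'$, so $G_{\Lambda,\beta}\ge g^2/288$ on $B\times B$. Every vertex of $\Lambda$ is within graph distance $dR$ of $B$. By Lemma~\ref{lem:chain},
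\[
\forall x,y\in\Lambda\qquad G_{\Lambda,\beta}(x,y)\ge c_1:=\rho(\beta)^{2dR}g^2/288.
\]

Now consider $Q_N$ for an arbitrary $N\ge n+2R$. Let $N'$ be the largest integer of the form $2^Jn+2R$ not exceeding $N$. Then $2N'>N$, so the $2^d$ cubes of side $N'$ placed in the corners of $Q_N$ cover $Q_N$ and share a vertex. Lemma~\ref{lem:chain} gives $G_{Q_N,\beta}\ge c_1^2$. For $N<n+2R$, it gives $G_{Q_N,\beta}\ge\rho(\beta)^{d(n+2R)}$.
\end{proof}

\section{Decorrelation of boundary spins}\label{sec:indep}

We label the faces of $Q_L$ by their outer normal vectors, so that it makes sense to fix a face while $L$ varies. In the following statement, it is essential that $a$ does not depend on $p$.

\begin{proposition}\label{prop:indep}
Let $\beta>\beta_c$. There exists $a\in(0,1)$ such that the following holds for every $p\ge2$ and every list of faces $F_1,\dots,F_p$, repetitions being allowed. Along some sequence $L\to\infty$, one can find $b_L\in(0,\beta]$ and distinct vertices $x_1^L\in F_1,\dots,x_p^L\in F_p$ of $Q_L$ such that, for every neutral $k\in\Z^p$,
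\[
G_{Q_L,b_L}\Big[\sum_{i=1}^pk_i\delta_{x_i^L}\Big]\xrightarrow[L\to\infty]{}\prod_{i=1}^pf_i(k_i),
\]
where $f_1,\dots,f_p$ are even functions on $\Z$ satisfying $a^{j^2}\le f_i(j)\le1$.
\end{proposition}

The proof uses the standard fact that covariances are small for a typical value of an external field. Proposition~\ref{prop:seed} allows us to add such a field for free.

\begin{proof}
Fix $\beta'\in(\beta_c,\beta)$, let $g\in(0,1]$ be the constant of Theorem~\ref{thm:cube} at $\beta'$, and set $a=g/6$. Let $\nu=\nu_{Q_L}$ and $H=L^{1/10}$. Apply Proposition~\ref{prop:seed} at $\beta'$, with $\Lambda=Q=Q_L$, $\mu=\nu$ and $\varepsilon=\beta-\beta'$. It provides $b_L\in[\beta',\beta]$ and $\tau_L=O(L^{-1/8})$. Abbreviate $G^s=G^{s\nu}_{Q_L,b_L}$, and let $\Cov^s$ be the corresponding covariance. By \eqref{eq:rot},
\begin{equation}\label{eq:nofield}
|G^s[l]-G^0[l]|\le\tau_L\qquad\text{for every neutral $l$ and every }s\in[0,H].
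\end{equation}
By Lemma~\ref{lem:start} and \eqref{eq:harm},
\begin{equation}\label{eq:onepoint}
G^s[j\delta_y]\ge a^{j^2}\qquad\text{for all }s\ge1,\ y\in Q_L,\ j\in\Z.
\end{equation}

Let $S,X_1,\dots,X_p$ be independent, with $S$ uniform in $[1,H]$ and $X_i$ uniform in $F_i$. Fix $k\in\Z^p$ and $i\le p$, and define
\[
l=\sum_{i'<i}k_{i'}\delta_{X_{i'}}\qquad\text{and}\qquad D_j=\Cov^S\big(\cos(l\cdot\theta),\cos(j\theta_{X_i})\big).
\]
We have
\[
\frac d{ds}G^s[l]=\sum_y\nu(y)\Cov^s\big(\cos(l\cdot\theta),\cos\theta_y\big).
\]
All the terms are nonnegative, and the integral of this derivative over $[1,H]$ is at most $1$. The vertex $X_i$ is independent of $(l,S)$, and its law is at most $2d\,\nu$. Hence $\mathrm E[D_1]\le2d/(H-1)$. Next, \eqref{eq:covgrad} applied to $(j+1)\delta_{X_i}$ and $j\delta_{X_i}$, together with \eqref{eq:onepoint}, gives
\[
D_{j+1}\le a^{-j^2}\big(D_j+\sqrt{D_1}\big),\qquad j\ge1.
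\]
By induction, each $D_j$ tends to $0$ in probability as $L\to\infty$. Writing $k'=k_i\delta_{X_i}$, we have
\[
G^S[l+k']-G^S[l]\,G^S[k']=D_{|k_i|}+\tfrac12\big(G^S[l+k']-G^S[l-k']\big).
\]
By \eqref{eq:sin}, this tends to $0$ in probability too. Using this for $i=1,\dots,p$, we conclude that
\[
\mathcal R_L(k):=\Big|G^S\Big[\sum_ik_i\delta_{X_i}\Big]-\prod_iG^S[k_i\delta_{X_i}]\Big|
\]
tends to $0$ in probability for every $k\in\Z^p$.

Since $\mathcal R_L(k)\le1$, the expectation of $\sum_k2^{-|k|}\mathcal R_L(k)$ tends to $0$. Also, the $X_i$ are distinct with probability tending to $1$. We can thus choose deterministic values $s_L,x_1^L,\dots,x_p^L$ of our random variables such that the vertices are distinct and $\mathcal R_L(k)\to0$ for every $k$. By diagonal extraction, we may assume that each $G^{s_L}[j\delta_{x_i^L}]$ converges to some $f_i(j)$. The proposition now follows from \eqref{eq:nofield} and \eqref{eq:onepoint}.
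\end{proof}

\section{Proof of Proposition~\ref{prop:main}}\label{sec:coarse}

Proposition~\ref{prop:indep} describes one block up to a small error. This cannot be used as it stands, because the errors of infinitely many interacting blocks would accumulate. We therefore convert it into an exact domination, at the price of adding to each spin a noise of fixed variance.

\subsection{From approximation to domination}

\begin{lemma}\label{lem:criterion}
Let $W'$ be a weight on $\T^p$, and let $(W_n)$ be ferromagnetic weights on $\T^p$ such that $\wh{W_n}(k)>0$ whenever $\wh{W'}(k)\neq0$. Set $\psi_n(k)=\wh{W'}(k)/\wh{W_n}(k)$ for these $k$, and $\psi_n(k)=0$ otherwise. Assume that $\psi_n$ converges in $\ell^1(\Z^p)$ to a function $\psi$ such that
\[
\forall\theta\in\T^p\qquad\sum_k\psi(k)e^{ik\cdot\theta}>0.
\]
Then $W_n\succeq W'$ for every $n$ large enough.
\end{lemma}

\begin{proof}
The Fourier series of $\psi_n$ is real and converges uniformly to that of $\psi$, so it is positive for $n$ large. For such $n$, the function $\psi_n$ is positive definite. Hence the matrix $\big(\psi_n(\frac{a-a'}2)\big)_{a,a'\in\mathcal C}$ is positive semidefinite for each coset $\mathcal C$ of $2\Z^p$. Its entrywise product with the matrix \eqref{eq:matrix} of the pair $(W_n,W_n)$ is the matrix \eqref{eq:matrix} of the pair $(W_n,W')$. We conclude by Schur's product theorem and Lemma~\ref{lem:dom}(a).
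\end{proof}

To check convergence in $\ell^1$, we need a lower bound on all Fourier coefficients. Finitely many of them are enough to provide it.

\begin{lemma}\label{lem:high}
Let $p\ge2$, $\lambda>0$, and let $W$ be a ferromagnetic weight on $\T^p$. If $\wh W(k)\ge e^{-\lambda|k|^2}$ for every neutral $k$ with $\|k\|_\infty\le p$, then $\wh W(k)\ge e^{-2\lambda|k|^2}$ for every neutral $k$.
\end{lemma}

\begin{proof}
Set $\lambda_0=\lambda$ and $\lambda_{j+1}=\lambda_j(1+4^{-j}/p)$, so that $\lambda_j\le\lambda e^{2/3}\le2\lambda$. We prove by induction that $\wh W(k)\ge e^{-\lambda_j|k|^2}$ for every neutral $k$ with $\|k\|_\infty\le2^jp$.

Let $k$ be neutral with $2^jp<\|k\|_\infty\le2^{j+1}p$. It has an even number of odd entries, so there is a neutral $z\in\{-1,0,1\}^p$ congruent to $k$ modulo $2$. The vectors $k_\pm=(k\pm z)/2$ are neutral and satisfy $\|k_\pm\|_\infty\le2^jp$. By \eqref{eq:par} and the induction hypothesis,
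\[
\wh W(k)\ge\wh W(k_+)^2\,\wh W(k_-)^2\ge e^{-\lambda_j(|k|^2+|z|^2)}.
\]
It remains to observe that $|z|^2\le p\le4^{-j}|k|^2/p$.
\end{proof}

\subsection{A block dominates a star}

Consider $p$ spins, each joined to a common centre by a Villain edge. Their weight is
\[
\Star_t(\theta_1,\dots,\theta_p)=\int_\T\prod_{i=1}^pV_t(\theta_i-\phi)\,d\phi.
\]
Its Fourier coefficient at $k$ is $e^{-t|k|^2/2}$ if $k$ is neutral, and $0$ otherwise.

\begin{proposition}\label{prop:star}
Let $\beta>\beta_c$. There exists $t>0$ such that the following holds for every $p\ge2$ and every list of faces $F_1,\dots,F_p$. There are $L\ge2$, $b\in(0,\beta]$ and distinct vertices $x_1\in F_1,\dots,x_p\in F_p$ of $Q_L$ such that the density $W$ of $(\theta_{x_1},\dots,\theta_{x_p})$ under $\av\cdot_{Q_L,b}$ satisfies $W\succeq\Star_t$.
\end{proposition}

\begin{proof}
Let $a$ be as in Proposition~\ref{prop:indep}, and set $\lambda=\log(2/a)$ and $t=4\lambda+4$. Let $W_L$ be the densities associated with the sequence given by that proposition. They are ferromagnetic by Lemma~\ref{lem:dom}. For neutral $k\ne0$, the limit of $\wh{W_L}(k)$ is at least $a^{|k|^2}>e^{-\lambda|k|^2}$. So Lemma~\ref{lem:high} applies for $L$ large, and gives
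\[
\psi_L(k):=\frac{e^{-t|k|^2/2}}{\wh{W_L}(k)}\le e^{-2|k|^2}\qquad\text{for every neutral }k.
\]
Extend $\psi_L$ by $0$ to $\Z^p$. By dominated convergence, it converges in $\ell^1$ to
\[
\psi(k)=\mathbf 1_{k\text{ neutral}}\prod_{i=1}^p\chi_i(k_i),\qquad\text{where }\chi_i(j)=\frac{e^{-tj^2/2}}{f_i(j)}.
\]
Each $\chi_i$ is even, with $\chi_i(0)=1$ and $0\le\chi_i(j)\le e^{-2j^2}$. Its Fourier series is thus at least $1-2\sum_{j\ge1}e^{-2j^2}\ge\frac12$. Therefore,
\[
\sum_k\psi(k)e^{ik\cdot\theta}=\int_\T\prod_{r=1}^p\Big(\sum_{j\in\Z}\chi_r(j)e^{ij(\theta_r-\phi)}\Big)d\phi\ge2^{-p}>0.
\]
By Lemma~\ref{lem:criterion}, any large enough $L$ in the sequence is suitable.
\end{proof}

The centres of two neighbouring stars will be joined by \emph{links}, each made of a Villain edge, an XY edge and another Villain edge in series. The weight of a link is the convolution
\[
\ell=V_t*e^{\beta\cos}*V_t.
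\]
One link may be very weak. However, $t$ does not depend on $p$, so we can put as many links in parallel as we wish.

\begin{lemma}\label{lem:parallel}
For all $t,\beta,\kappa>0$, we have $\ell^N\succeq V_{1/\kappa}$ for every $N$ large enough.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:dom}, the weights $\ell$ and $\ell^N$ are ferromagnetic. The Fourier coefficients of $\ell$ are nonnegative and summable, and $\wh\ell(1)=e^{-t}\rho(\beta)>0$. Hence $\ell$ attains its maximum only at $0$, and $\wh{\ell^N}(j)\to1$ for every $j$. For $N$ large, we have $\wh{\ell^N}(1)\ge e^{-1/4\kappa}$, and then $\wh{\ell^N}(j)\ge e^{-j^2/4\kappa}$ by \eqref{eq:harm}. By dominated convergence, $e^{-j^2/2\kappa}/\wh{\ell^N}(j)$ converges in $\ell^1(\Z)$ to $e^{-j^2/2\kappa}$. The Fourier series of the limit is $V_{1/\kappa}>0$, so Lemma~\ref{lem:criterion} applies.
\end{proof}

\subsection{Assembling the blocks}

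\begin{proof}[Proof of Proposition~\ref{prop:main}]
Let $t$ be given by Proposition~\ref{prop:star} and let $c_0\in(0,1]$ be the constant of Theorem~\ref{thm:cube}. Both depend only on $\beta$ and $d$. Given $\kappa$, choose $N$ by Lemma~\ref{lem:parallel}. Apply Proposition~\ref{prop:star} with $p=2dN+1$, to a list that contains each face $N$ times, followed by one arbitrary face. We obtain $L$, $b$, $W$ and distinct vertices $x_1,\dots,x_p$, which we call \emph{terminals}. Thus $N$ terminals are assigned to each face, and the last terminal $x_p$ is spare.

We place a mirror image of $Q_L$ in each block. For $u\in\Z^d$, define $\iota_u:Q_L\to Lu+Q_L$ by
\[
(\iota_ux)_i=\begin{cases}Lu_i+x_i&\text{if $u_i$ is even,}\\ Lu_i+L-1-x_i&\text{if $u_i$ is odd,}\end{cases}
\]
where $x_i$ stands here for the $i$-th coordinate of $x$. If $u$ and $u'$ are neighbours, there is exactly one face $F$ of $Q_L$ such that $\iota_ux$ and $\iota_{u'}x$ are neighbours for every $x\in F$. For fixed $u$, distinct neighbours $u'$ give distinct faces. The $N$ terminals assigned to $F$ define $N$ edges between the two blocks, which we call \emph{bridges}. Each copy of a terminal belongs to at most one bridge, and the copy $r_u$ of the spare terminal in the block $u$ belongs to none.

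We may assume that $U$ is finite. If $u=v$, the claim follows from Theorem~\ref{thm:cube}, so let $u\ne v$. In the XY model on $LU+Q_L$, lower the couplings inside the blocks from $\beta$ to $b$, and delete all the edges between blocks except the bridges. By monotonicity, this can only decrease the correlation between $r_u$ and $r_v$. Next, integrate out all the spins except the copies of the terminals. Writing $\theta^z\in\T^p$ for the remaining spins of the block $z$, we are left with the weight
\[
\prod_{z\in U}W(\theta^z)\prod_{\text{bridges }yy'}e^{\beta\cos(\theta_y-\theta_{y'})}.
\]
By Lemma~\ref{lem:dom}, it dominates the weight
\[
\prod_{z\in U}\Star_t(\theta^z)\prod_{\text{bridges }yy'}e^{\beta\cos(\theta_y-\theta_{y'})}.
\]
In the latter, reintroduce the centres $(\phi_z)_{z\in U}$ of the stars, and integrate out all the terminal spins except $\theta_{r_u}$ and $\theta_{r_v}$. Each bridge becomes a link, and each unused terminal contributes a factor $1$. The resulting weight is
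\[
V_t(\theta_{r_u}-\phi_u)\,V_t(\theta_{r_v}-\phi_v)\prod_{zz'\in E(U)}\ell(\phi_z-\phi_{z'})^N.
\]
Under it, $\av{\cos(\theta_{r_u}-\theta_{r_v})}=e^{-t}\av{\cos(\phi_u-\phi_v)}$. By the choice of $N$ and Lemma~\ref{lem:dom}, the weight of the centres dominates the Villain weight on $U$ at inverse temperature $\kappa$. Using \eqref{eq:mono} for each of the two dominations, we get
\[
G_{LU+Q_L,\beta}(r_u,r_v)\ge e^{-t}\,G^\Vil_{U,\kappa}(u,v).
\]
Finally, $x$ lies in the same block as $r_u$, and $y$ in the same block as $r_v$. Theorem~\ref{thm:cube} and Lemma~\ref{lem:chain} give the result with $c=c_0^2e^{-t}$.
\end{proof}

\section{Proof of the slab theorems}\label{sec:slabs}

\subsection{From the bulk to slabs}

\begin{proof}[Proof of Theorem~\ref{thm:exponent}]
Given $\eta$, take $\kappa$ as in \ref{q:FS}, and let $L_0$ be the block size that Proposition~\ref{prop:main} associates with $\kappa$. For $U=\Z^2\times\{0\}^{d-2}$, we have $L_0U+Q_{L_0}=\Slab_{L_0}$. Hence there is $c>0$ such that $G_{\Slab_{L_0},\beta}(x,y)\ge c(1+|x-y|)^{-\eta}$ for all $x,y\in\Slab_{L_0}$.

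Now let $L\ge L_0$ and $x,y\in\Slab_L$, and let $x',y'$ be their projections onto $\Z^2\times\{0\}^{d-2}$. The vertices $x$ and $x'$ lie in a common cube of side $L$ contained in $\Slab_L$, and so do $y$ and $y'$. We conclude by Theorem~\ref{thm:cube}, Lemma~\ref{lem:chain} and monotonicity.
\end{proof}

\subsection{From slabs to the bulk}

It remains to show that slow decay in a slab forces $\Z^d$ to be magnetised. In the absence of exponential decay, \ref{q:LR} gives a lower bound of order $1/r$ on the correlations at distance $r$ in a slab. In the absence of magnetisation, \ref{q:IR} gives an upper bound of order $r^{2-d}$ in $\Z^d$. For $d=3$ the two bounds are compatible, so we first improve the former by sprinkling. Write $\|x\|=\max(|x_1|,|x_2|)$ for the horizontal norm.

\begin{lemma}\label{lem:gain}
Let $L\ge1$ and $0<\beta'<\beta$. There exists $\alpha>0$ such that, for all $x,y\in\Slab_L$ with $\|x-y\|\ge1$,
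\[
G_{\Slab_L,\beta}(x,y)\ge\|x-y\|^\alpha\,G_{\Slab_L,\beta'}(x,y).
\]
\end{lemma}

\begin{proof}
Let $\Lambda\subset\Slab_L$ be a finite connected set containing $x$ and $y$, and let $b\in[\beta',\beta]$. Write $G=G_{\Lambda,b}$, $r=\|x-y\|$ and $l=\delta_x-\delta_y$, and note that $G[l]>0$. For an edge $e=zz'$, set $k_e=\delta_z-\delta_{z'}$ and
\[
D_e=\Cov\big(\cos(l\cdot\theta),\cos(k_e\cdot\theta)\big)/G[l]\ge0.
\]
Then $\frac d{db}\log G[l]=\sum_eD_e$.

For $0\le j<r$, let $A_j=\{z\in\Lambda:\|z-x\|\le j\}$, and let $\Pi_j$ be the set of edges $zz'\in E(\Lambda)$ with $z\in A_j$ and $z'\notin A_j$. The sets $\Pi_j$ are disjoint, and $|\Pi_j|\le8(j+1)L^{d-2}$. Apply the operator $\sum_{z\in A_j}\partial/\partial\theta_z$ to the product of $\sin(l\cdot\theta)$ and the density \eqref{eq:XY}. The result has integral zero. As $x\in A_j$ and $y\notin A_j$, this means that
\[
G[l]=b\sum_{e\in\Pi_j}\av{\sin(l\cdot\theta)\sin(k_e\cdot\theta)}_{\Lambda,b}
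=\frac b2\sum_{e\in\Pi_j}\big(G[l-k_e]-G[l+k_e]\big).
\]
Let $\Sigma_j=\sum_{e\in\Pi_j}D_e$. Dividing by $G[l]$ and using \eqref{eq:sin} and the Cauchy--Schwarz inequality, we get
\[
1\le\beta\sum_{e\in\Pi_j}\sqrt{D_e^2+2D_e}\le\beta\Big(\Sigma_j+\sqrt{2|\Pi_j|\Sigma_j}\Big).
\]
Hence $\Sigma_j\ge c/(j+1)$ for some $c=c(\beta,L,d)>0$. Summing over $j$ gives $\frac d{db}\log G[l]\ge c\log r$. Integrating over $[\beta',\beta]$ and letting $\Lambda$ increase to $\Slab_L$ proves the lemma, with $\alpha=c(\beta-\beta')$.
\end{proof}

\begin{lemma}\label{lem:IR}
Let $L\ge1$, and let $\beta>0$ be such that $m^*(\beta)=0$. Set $R_n=\{x\in\Slab_L:\|x\|\le n\}$. There exists $C$ such that
\[
\forall n\ge1\qquad\sum_{x,y\in R_n}G_{\Z^d,\beta}(x,y)\le Cn^3.
\]
\end{lemma}

\begin{proof}
We first dispose of the zero mode on the torus. Let $\av\cdot^{\rm per}_N$ be the zero-field measure on $(\Z/N\Z)^d$ and let $M=N^{-d}\sum_xe^{i\theta_x}$. The torus is obtained from $Q_N$ by adding $dN^{d-1}$ edges. For a constant field $h>0$, monotonicity therefore gives
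\[
\av{e^{hN^d\re M}}^{\rm per}_N\le e^{2\beta dN^{d-1}}\frac{Z^h_{Q_N,\beta}}{Z_{Q_N,\beta}}
\le\exp\big(2\beta dN^{d-1}+hN^dm^h_{\Z^d,\beta}(0)\big).
\]
Given $\varepsilon>0$, choose $h$ such that $m^h_{\Z^d,\beta}(0)<\varepsilon$. By Markov's inequality, the probability that $\re M\ge\varepsilon$ tends to $0$ as $N\to\infty$. By rotation invariance, $M$ tends to $0$ in probability. Thus $N^{-d}\sum_xG^{\rm per}_N(0,x)=\av{|M|^2}^{\rm per}_N$ tends to $0$.

By monotonicity, $G_{\Z^d,\beta}\le\liminf_NG^{\rm per}_N$. Expand $G_N^{\rm per}$ in Fourier modes, apply \ref{q:IR} to the nonzero ones, and let $N\to\infty$. Since $|q|^{-2}$ is locally integrable, we obtain
\[
\sum_{x,y\in R_n}G_{\Z^d,\beta}(x,y)\le C\int_{[-\pi,\pi]^d}\Big|\sum_{x\in R_n}e^{iq\cdot x}\Big|^2\frac{dq}{|q|^2}.
\]
Here and below, $C$ depends on $\beta$, $L$ and $d$ only. Write $q'=(q_1,q_2)$ and $\varphi_n(q')=\sum_{x'\in\{-n,\dots,n\}^2}e^{iq'\cdot x'}$. The sum over $R_n$ has modulus at most $L^{d-2}|\varphi_n(q')|$, and the integral of $|q|^{-2}$ over $q_3,\dots,q_d$ is at most $C/|q'|$. By Parseval's identity, the right-hand side is thus at most
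\[
C\int_{[-\pi,\pi]^2}\frac{|\varphi_n(q')|^2}{|q'|}dq'
\le Cn^4\int_{|q'|\le1/n}\frac{dq'}{|q'|}+Cn\int_{[-\pi,\pi]^2}|\varphi_n(q')|^2dq'\le Cn^3.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slab}]
If $\beta>\beta_c$, Theorem~\ref{thm:exponent} shows that $\beta_\BKT(\Slab_L)\le\beta$ for $L$ large. It therefore suffices to prove that $\beta_\BKT(\Slab_L)\ge\beta_c$ for every $L$.

Let $\beta>\beta'>\beta_\BKT(\Slab_L)$. For every $r\ge1$, we have
\begin{equation}\label{eq:simon}
\max_{x\in\Slab_L}\ \sum_{y\in\Slab_L:\ \|y-x\|=r}G_{\Slab_L,\beta'}(x,y)\ge1.
\end{equation}
Indeed, the set $\{y\in\Slab_L:\|y-x\|=r\}$ separates $x$ from every vertex at horizontal distance more than $r$. If \eqref{eq:simon} failed, iterating \ref{q:LR} would give exponential decay at $\beta'$.

By invariance under horizontal translations, for each $r$ the maximum in \eqref{eq:simon} is attained in every column $\{x'\}\times\{0,\dots,L-1\}^{d-2}$, $x'\in\Z^2$. Sum over the columns of $R_n$ and over $r\le n$. By monotonicity and Lemma~\ref{lem:gain},
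\[
\sum_{x,y\in R_{2n}}G_{\Z^d,\beta}(x,y)\ge n^2\sum_{r=1}^nr^\alpha\ge\frac{n^{3+\alpha}}{1+\alpha}.
\]
By Lemma~\ref{lem:IR}, this is possible only if $m^*(\beta)>0$. Hence $\beta\ge\beta_c$ for every $\beta>\beta_\BKT(\Slab_L)$, which completes the proof.
\end{proof}

\end{document}
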